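\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ps}{\Psi_\Upsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\LY}{\mathrm{LY}}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title[From Li-Yau inequalities to heat kernel bounds]{From Li-Yau inequalities to Harnack inequalities and two-sided heat kernel bounds for arbitrary symmetric jump kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the main consequences of the Li-Yau inequality on manifolds persist for symmetric non-local operators, with no assumption on the size, range or regularity of the jump kernel and none on the geometry of the state space. For a conservative operator $L$ with a positive continuous heat kernel, the inequality $-L(\log u)\le n/t$ alone implies a Harnack inequality, volume doubling and a Poincar\'e inequality in the intrinsic metric, and upper and lower heat kernel bounds which match up to a dilation of time by $1\pm\eps$. The Gaussian exponent is replaced by the action of a non-local Hamilton-Jacobi equation. All constants depend only on $n$ and $\eps$. In particular, the condition $CDE(n,0)$ on a finite weighted graph yields doubling, Poincar\'e and Gaussian estimates that are independent of degrees and weights. We also determine when a stable-like operator of order $\beta$ satisfies the Li-Yau inequality: exactly when its semigroup is H\"older regularizing with an exponent greater than $\beta/2$.
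\end{abstract}

\maketitle

\noindent \textbf{Keywords:} Li-Yau inequality, Harnack inequality, non-local diffusion, heat kernel estimates, volume doubling, Hamilton-Jacobi equation, stable-like operators

\noindent \textbf{MSC(2020)}: 35K08, 35R11, 31C25, 60J76, 60J27

\section{Introduction}
On a complete Riemannian manifold of dimension $Q$ with non-negative Ricci curvature, positive solutions of the heat equation obey the Li-Yau inequality $-\Delta(\log u)\le n/t$ with $n=Q/2$. Its importance lies in what can be deduced from it. In \cite{LY} it leads to a sharp parabolic Harnack inequality and to the heat kernel estimate
\begin{equation}\label{eq:classical}
\frac{C_\eps^{-1}}{V(x,\sqrt t)}\exp\Big(-\frac{d(x,y)^2}{4(1-\eps)t}\Big)\le p_t(x,y)\le \frac{C_\eps}{V(x,\sqrt t)}\exp\Big(-\frac{d(x,y)^2}{4(1+\eps)t}\Big),
\end{equation}
where $V(x,r)$ is the volume of a ball and $C_\eps$ depends only on $n$ and $\eps$. Volume doubling can also be obtained by heat flow methods, see \cite{BG}. Baudoin and Yang \cite{BY} recently showed that on a strongly local Dirichlet space a Li-Yau inequality by itself implies doubling, Poincar\'e inequalities and Gaussian bounds, and they characterized its validity by gradient estimates.

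For non-local operators
\begin{equation}\label{eq:L}
Lf(x)=\int_M\big(f(y)-f(x)\big)\,k(x,\mathrm{d}y),
\end{equation}
Li-Yau inequalities have been derived from curvature-dimension conditions on graphs in \cite{BHLLMY,DKZ,Mun}, and for long-range jumps on $\mathbb Z$ in \cite{KWZ}. Weber and Zacher \cite{WZ} reduced the problem to the heat kernel and proved
\begin{equation}\label{eq:WZ}
-L(\log u)\le \frac nt
\end{equation}
for the fractional Laplacian $L=-(-\Delta)^{\beta/2}$ on $\R^Q$. H.~Li \cite{Li} showed that their constant tends to $Q/2$ as $\beta\to2$. The survey \cite{Za} puts two questions at the centre of the subject: when does an operator \eqref{eq:L} satisfy a Li-Yau inequality, and does such an inequality imply a parabolic Harnack inequality?

The second question has so far been treated case by case. On graphs one moves along one edge at a time, so the constants involve the edge weights. For the fractional Laplacian, the argument in \cite{WZ} uses the explicit kernel, gives an exponential factor where a polynomial one is expected, and degenerates as $\beta\to2$. Doubling and Gaussian bounds were proved in \cite{HLLY} under the condition $CDE'(n,0)$ together with a lower bound on the transition probabilities. See \cite{GHH,Mun2,PR} for Bakry-\'Emery curvature on graphs of bounded geometry, and also \cite{Zh}. The theory of heat kernel estimates for jump processes in \cite{CK,CKW,GrHH} starts from a given doubling metric and a given profile of the kernel. For a general $k$ there is neither, and it is not obvious what should replace the two sides of \eqref{eq:classical}.

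In this article we answer the second question for all symmetric kernels, and we find and prove the counterpart of \eqref{eq:classical}. The kernel may be discrete, singular or of unbounded range. Apart from \eqref{eq:WZ} we assume only qualitative properties of the semigroup. Theorem \ref{thm:harnack} gives the Harnack inequality
\[
u(t_1,x)\le e^{n/2}\Big(\frac{t_2}{t_1}\Big)^n\frac{p_{t_2-t_1}(x,x)}{p_{t_2-t_1}(x,y)}\,u(t_2,y),\qquad 0<t_1<t_2.
\]
Theorem \ref{thm:geometry} shows that the intrinsic metric of $L$ is volume doubling, that it supports a Poincar\'e inequality, and that $p_t(x,x)\asymp 1/V(x,\sqrt t)$. Our main result, Theorem \ref{thm:main}, then states that for all $x,y\in M$, $t>0$ and $\eps\in(0,1)$,
\begin{equation}\label{eq:main}
\eps^n\, e^{-D_{(1-\eps)t}(x,y)}\le\frac{p_t(x,y)}{p_t(x,x)}\le e^{6n/\eps}\,e^{-D_{(1+\eps)t}(x,y)}.
\end{equation}
Here $D_t$ is the action of the Hamilton-Jacobi equation $\partial_tv=\Ps(v)$, where $\Ps$ is the non-local squared gradient of \cite{DKZ,WZ}. It is defined from $k$ alone, and its local analogue is $d^2/4t$. As no constant multiplies $D_t$, the estimate is precise for polynomial tails as well as for Gaussian or Poissonian ones.

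We answer the first question for stable-like kernels of order $\beta$ on Ahlfors regular spaces. By Theorem \ref{thm:criterion}, inequality \eqref{eq:WZ} holds if and only if the semigroup is H\"older regularizing with some exponent $\gamma>\beta/2$. It therefore holds for all invariant stable-like kernels on Carnot groups, and it can fail for measurable kernels on $\R^Q$. We do not obtain a criterion for kernels outside this class.

Neither geodesics nor a chain rule are available, and three arguments take their place. We read \eqref{eq:WZ} as a mean value inequality for $\log u$, to be combined with Jensen's inequality. We obtain a Gaussian lower bound from analyticity in time instead of chaining; complex time was used for upper bounds in \cite{CS}. Finally, we prove a Cauchy-Schwarz inequality for $\Ps$ with constant one, which lets us run Davies' method of exponential weights \cite{Dav1} without loss. The control of moments by Fisher information is an idea of Nash \cite{Na}, see also \cite{BY}.

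Section \ref{sec:harnack} contains the framework and the Harnack inequality. The intrinsic geometry is studied in Section \ref{sec:geometry}, and \eqref{eq:main} is proved in Section \ref{sec:main}. Sections \ref{sec:discrete} and \ref{sec:stable} treat graphs and stable-like operators.

\section{A mean value principle for deriving Harnack inequalities}\label{sec:harnack}
Let $M$ be a separable metrizable space and $\mu$ a $\sigma$-finite Borel measure with full support. Let $k(x,\mathrm dy)$ be a kernel which does not charge $x$ and is finite outside every neighbourhood of $x$. We suppose that $J(\mathrm dx,\mathrm dy)=\mu(\mathrm dx)k(x,\mathrm dy)$ is symmetric. With $\nabla f(x,y)=f(y)-f(x)$ and $\Upsilon(z)=e^z-1-z$, set
\begin{gather*}
\Gamma(f)(x)=\frac12\int(\nabla f)^2\,k(x,\mathrm dy),\qquad \Ps(f)(x)=\int\Upsilon(\nabla f)\,k(x,\mathrm dy),\\
\cE(f,g)=\frac12\iint\nabla f\,\nabla g\dd J,\qquad \cF=\{f\in L^2(\mu):\cE(f,f)<\infty\}.
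\end{gather*}
Integrals without an indicated measure are taken with respect to $\mu$. By symmetry, changing $f$ on a $\mu$-null set changes $\nabla f$ only on a $J$-null set. Inequalities involving $\Gamma$ or $\Ps$ are understood $\mu$-a.e. Our standing assumptions are the following.
\begin{itemize}
\item[(A1)] $\cF$ is dense in $L^2(\mu)$. We denote by $L$ the generator of the Dirichlet form $(\cE,\cF)$ and put $P_t=e^{tL}$.
\item[(A2)] $P_t$ has a positive, symmetric kernel $p_t(x,y)$, jointly continuous in $(t,x,y)$, which satisfies the Chapman-Kolmogorov equation everywhere. Moreover, $P_t1(x)=1$ and $\lim_{t\to0}P_tf(x)=f(x)$ for all $x\in M$ and $f\in C_b(M)$.
\end{itemize}
They hold, for example, on finite connected graphs and for the fractional Laplacian.

Write $p_t^x=p_t(x,\cdot)$ and $\theta_t(x)=p_t(x,x)$. Then $\|p_t^x\|_2^2=\theta_{2t}(x)$ is non-increasing in $t$, and $p_t^x=P_{t/2}p_{t/2}^x$ lies in the domain of $L$. The formula $p_z(x,y)=\langle e^{(z-2s)L}p_s^x,p_s^y\rangle$, $0<2s\le\re z$, extends the heat kernel holomorphically to $\re z>0$, with
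\begin{equation}\label{eq:complex}
|p_z(x,y)|^2\le\theta_{\re z}(x)\,\theta_{\re z}(y).
\end{equation}
By Cauchy's estimates $\partial_t^2p$ is locally bounded. Hence $\partial_tp$ is jointly continuous, and $\partial_tp_t^x=Lp_t^x$.

For positive $u$ we abbreviate $N(u)=u\,\Ps(\log u)$. Evaluating the inner integral below, one finds
\begin{equation}\label{eq:N}
N(u)(x)=\int(\nabla u)^2\int_0^1\frac{s\dd s}{(1-s)u(x)+su(y)}\;k(x,\mathrm dy).
\end{equation}
In particular, $N(u+\delta)\le N(u)$ for $\delta>0$. Given $\varphi:(0,\infty)\to[0,\infty)$, we say that $\LY_\varphi$ holds if
\[
N(p_t^y)\le\partial_tp_t^y+\varphi(t)\,p_t^y\qquad\text{for all }t>0,\ y\in M.
\]
For $\varphi(t)=n/t$ with $n>0$ we write $\LY_n$. In view of the identity $L(\log u)=Lu/u-\Ps(\log u)$, this is \eqref{eq:WZ} for the heat kernel, in a form which does not require $L(\log u)$ to exist. We also use the inequality of \cite{BHLLMY},
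\[
2\Gamma\big(\sqrt{p_t^y}\big)\le\partial_tp_t^y+\frac nt\,p_t^y\qquad\text{for all }t>0,\ y\in M,
\]
which we call $\LY_n'$. It is implied by $\LY_n$, because $\Upsilon(z)-(e^{z/2}-1)^2=2\Upsilon(z/2)\ge0$. Under either condition,
\begin{equation}\label{eq:mono}
t\mapsto t^np_t(x,y)\ \text{ is non-decreasing for all }x,y\in M.
\end{equation}

\begin{lemma}\label{lem:mean}
Let $r,t>0$ and $x,y\in M$.
\begin{itemize}
\item[(i)] Under $\LY_\varphi$, the function $\log p_t^y$ is integrable with respect to $p_r^x\mu$, and
$\log p_t(x,y)\le P_r(\log p_t^y)(x)+r\varphi(t)$.
\item[(ii)] Under $\LY_n'$, we have $\sqrt{p_t(x,y)}\le e^{nr/2t}\,P_r\big(\sqrt{p_t^y}\big)(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $u=p_t^y$ and $U=u+\delta$ with $\delta>0$. Let $h=\log$ in case (i) and $h=2\sqrt{\,\cdot\,}$ in case (ii). For $0\le g\in\cF\cap L^1\cap L^\infty$, both $h(U)-h(\delta)$ and $gh'(U)$ belong to $\cF$. Define
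\[
R(z,w)=h(U(z))+h'(U(z))\big(U(w)-U(z)\big)-h(U(w))\ge0 .
\]
At the point $(z,w)$ we have $\nabla h(U)\nabla g-\nabla U\,\nabla(gh'(U))=g(z)R(z,w)+g(w)R(w,z)$. Integration yields a weak form of the chain rule substitute of \cite{DKZ,WZ},
\[
\cE(h(U),g)+\int g\,h'(U)\,Lu=\int g(z)\int R(z,w)\,k(z,\mathrm dw)\dd\mu(z).
\]
The inner integral equals $N(U)/U\le N(u)/U$ in case (i), and $2\Gamma(\sqrt U)/\sqrt U\le2\Gamma(\sqrt u)/\sqrt U$ in case (ii). When the hypothesis is inserted, the terms with $Lu$ cancel, and we get, respectively,
\[
\cE(\log U,g)\le\varphi(t)\int g,\qquad \cE(\sqrt U,g)\le\frac n{2t}\int g\sqrt U .
\]
By truncation these inequalities extend to $g=p_r^x$. Since $\frac{\mathrm d}{\mathrm dr}P_rh(U)(x)=-\cE(h(U),p_r^x)$, the function $P_r(\log U)(x)+r\varphi(t)$, respectively $e^{nr/2t}P_r\sqrt U(x)$, is non-decreasing in $r$. As $h(U)$ is continuous and bounded below, (A2) gives $\liminf_{r\to0}P_rh(U)(x)\ge h(U(x))$. This proves the inequalities with $U$ in place of $u$. They pass to the limit $\delta\to0$ by monotone convergence, since $P_ru(x)<\infty$.
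\end{proof}

Under $\LY_\varphi$ the quantity $H_r(x)=\int p_r^x\log p_r^x$ is thus finite, and $H_r(x)\le\log\theta_{2r}(x)$ by Jensen's inequality.

\begin{lemma}\label{lem:jensen}
Assume $\LY_\varphi$. If $r,s>0$, $x,y\in M$ and $P_r|w|(x)<\infty$, then
\[
\log P_s(e^w)(y)\ge\log p_s(x,y)-r\varphi(s)-H_r(x)+P_rw(x).
\]
\end{lemma}
\begin{proof}
We have $P_s(e^w)(y)=\int\exp(\log p_s^y+w-\log p_r^x)\,p_r^x$. Apply Jensen's inequality for the probability measure $p_r^x\mu$, and then Lemma \ref{lem:mean}(i) to $\log p_s^y$.
\end{proof}

\begin{theorem}\label{thm:harnack}
Assume $\LY_\varphi$, and let $u(t,x)=\int p_t(x,z)\,\nu(\mathrm dz)$ with a non-negative measure $\nu$. Let $x,y\in M$, $0<t_1<t_2$ and $s=t_2-t_1$. Then for every $r>0$,
\begin{equation}\label{eq:harnack1}
u(t_1,x)\le\frac{\exp\big(r\varphi(t_1)+r\varphi(s)+H_r(x)\big)}{p_s(x,y)}\;u(t_2,y).
\end{equation}
In particular, $\LY_n$ implies
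\begin{equation}\label{eq:harnack2}
u(t_1,x)\le e^{n/2}\Big(\frac{t_2}{t_1}\Big)^n\frac{p_s(x,x)}{p_s(x,y)}\;u(t_2,y).
\end{equation}
\end{theorem}
\begin{remark}
(i) Nothing is lost in \eqref{eq:harnack1} in the Euclidean model. If we insert the Gaussian kernel of $\R^Q$, $\varphi(t)=Q/2t$ and $r=t_1s/t_2$, the factor becomes $(t_2/t_1)^{Q/2}e^{|x-y|^2/4s}$, which is the sharp constant of \cite{LY}.

(ii) For the fractional heat equation, every positive strong solution has the required form by \cite{BPSV}, and the quotient in \eqref{eq:harnack2} is comparable to $(1+|x-y|s^{-1/\beta})^{Q+\beta}$. Polynomial Harnack estimates are known from heat kernel bounds \cite{BSV}; here one follows from the Li-Yau inequality. By \cite{Li}, the factor in \eqref{eq:harnack2} converges as $\beta\to2$ to $e^{Q/4}$ times the classical one.

(iii) The restriction to solutions on all of $M$ is necessary. The operator $-\sum_{i=1}^Q(-\partial_i^2)^{\beta/2}$ satisfies $\LY_n$ by \cite{WZ}, its heat kernel being a product. For such operators the Harnack inequality can fail for non-negative functions which are harmonic only in a ball, see \cite{BC}.
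\end{remark}
\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Take $w=\log p_{t_1}^z$ in Lemma \ref{lem:jensen}. Then $P_s(e^w)(y)=p_{t_2}(y,z)$, and $P_rw(x)\ge\log p_{t_1}(x,z)-r\varphi(t_1)$ by Lemma \ref{lem:mean}(i). This is \eqref{eq:harnack1} for $\nu=\delta_z$, and integration in $z$ gives the general case. For \eqref{eq:harnack2} choose $r=t_1s/2t_2$. Then $nr/t_1+nr/s=n/2$, and $e^{H_r(x)}\le\theta_{2r}(x)\le(t_2/t_1)^n\theta_s(x)$ by \eqref{eq:mono}.
\end{proof}

\section{Volume doubling and Poincar\'e inequalities}\label{sec:geometry}
In this section we assume only $\LY_n'$. The letters $c,C$ denote positive constants depending only on $n$, and $\asymp$ means comparability up to such constants. As in \cite{Dav2}, the intrinsic distance is
\[
d(x,y)=\sup\{\psi(x)-\psi(y):\psi\in C_b(M),\ \Gamma(\psi)\le1\}.
\]
We call the functions $\psi$ in this supremum admissible. The balls $B(x,r)=\{y:d(x,y)\le r\}$ are closed, and we put $V(x,r)=\mu(B(x,r))$. In general $d$ is not a length metric. For the fractional Laplacian it is a multiple of $|x-y|^{\beta/2}$.

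\begin{lemma}\label{lem:basic}
Let $t>0$ and $x,y\in M$.
\begin{itemize}
\item[(i)] $p_t(x,y)\le e^{n/2}\theta_t(x)$.
\item[(ii)] The map $t\mapsto p_t^x$ is $C^1$ in $L^1(\mu)$, $\int\partial_tp_t^x=0$, and $\int\Gamma(\sqrt{p_t^x})\le n/2t$.
\item[(iii)] If $0\le f\le1$, then $P_tf$ is continuous, $|\partial_tP_tf|\le n/t$ and $\Gamma(P_tf)\le2n/t$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Use Lemma \ref{lem:mean}(ii) with $r=t/2$, together with $\int p^x_{t/2}\sqrt{p_t^y}\le\theta_t(x)^{1/2}$.

(ii) The function $q_t^x=\partial_tp_t^x+\frac ntp_t^x$ is non-negative. Tonelli's theorem gives $\int_a^bt^n\big(\int q_t^x\big)\dd t=b^n-a^n$, so for almost every $t$ the function $\partial_tp_t^x$ is integrable with integral zero. This extends to every $t$, because $\partial_tp_t^x=P_{t-s}\partial_sp_s^x$ for $s<t$. Thus $\int q_t^x=n/t$. By Scheff\'e's lemma, $p_t^x$ and $q_t^x$ depend continuously on $(t,x)$ in $L^1$. The last assertion follows by integrating $\LY_n'$.

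(iii) Continuity follows from the proof of (ii), and $\partial_tP_tf(x)=\int q_t^xf-\frac ntP_tf(x)$ lies in $[-n/t,n/t]$. The triangle inequality in $L^2(f\mu)$ shows that
$(\nabla\sqrt{P_tf})^2\le\int(\nabla\sqrt{p_t^z})^2f(z)\dd\mu(z)$. Hence $2\Gamma(\sqrt{P_tf})(x)\le\int q_t^xf\le n/t$. Finally, $\Gamma(P_tf)\le4\Gamma(\sqrt{P_tf})$ since $P_tf\le1$.
\end{proof}

\begin{lemma}\label{lem:parts}
If $h$ and $\Gamma(h)$ are bounded, then $\int h\,\partial_tp_t^x=-\cE(p_t^x,h)$, and the double integral converges absolutely. Moreover, every admissible $\psi$ satisfies
\begin{equation}\label{eq:moment}
\int|\psi-\psi(x)|\,p_t^x\le\sqrt{8nt}.
\end{equation}
\end{lemma}
\begin{proof}
Let $p=p_t^x$. Factorizing $\nabla p$ as a difference of squares and using the Cauchy-Schwarz inequality and Lemma \ref{lem:basic}(ii), we obtain
\begin{equation}\label{eq:fisher}
\frac12\iint|\nabla p||\nabla h|\dd J\le2\Big(\int\Gamma(\sqrt p)\Big)^{1/2}\Big(\int p\,\Gamma(h)\Big)^{1/2}\le\Big(\frac{2n}t\|\Gamma(h)\|_\infty\Big)^{1/2}.
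\end{equation}
Let $\chi=P_T1_K$, where $\mu(K)<\infty$. From $\nabla(\chi h)(z,w)=\chi(z)\nabla h+h(w)\nabla\chi$ we see that $\chi h\in\cF$, so $\int\chi h\,Lp=-\cE(p,\chi h)$. Estimate \eqref{eq:fisher} for $\chi$ and Lemma \ref{lem:basic}(iii) give
\[
\Big|\int\chi h\,Lp+\frac12\iint\chi(z)\,\nabla p\,\nabla h\dd J(z,w)\Big|\le\frac{2n\|h\|_\infty}{\sqrt{tT}}.
\]
Let $K\uparrow M$, so that $\chi\uparrow1$, and then $T\to\infty$. This proves the identity. For $h=|\psi-\psi(x)|$ it shows, together with \eqref{eq:fisher}, that $|\partial_tP_th(x)|\le\sqrt{2n/t}$. Integration from $0$ yields \eqref{eq:moment}.
\end{proof}

\begin{theorem}\label{thm:geometry}
Assume $\LY_n'$. Then $d$ is a finite metric, and the following statements hold for all $x,y\in M$ and $t>0$, with constants $c,C,K$ depending only on $n$.
\begin{itemize}
\item[(a)] $p_t(x,x)\asymp1/V(x,\sqrt t)$, and $V(x,R)\le C(R/r)^{2n}V(x,r)$ for $0<r\le R$.
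\item[(b)] $p_t(x,y)\ge\frac12\,p_t(x,x)\exp(-Cd(x,y)^2/t)$.
\item[(c)] For $B=B(x,r)$, $B^*=B(x,Kr)$ and every Borel function $f$ on $B^*$,
\[
\inf_{a\in\R}\int_B(f-a)^2\le Cr^2\iint_{B^*\times B^*}(\nabla f)^2\dd J.
\]
\item[(d)] If $d\le\sigma$ holds $J$-a.e.\ and $t\ge\sigma d(x,y)$, then
\[
p_t(x,y)\le C\,p_t(x,x)\exp(-c\,d(x,y)^2/t).
\]
\item[(e)] If $(M,d)$ has diameter $R\in(0,\infty)$, then the spectral gap of $L$ satisfies $\lambda_1\asymp R^{-2}$.
\end{itemize}
\end{theorem}
\begin{remark}
Under $\LY_n$, part (b) turns \eqref{eq:harnack2} into the familiar form
\[
u(t_1,x)\le C\Big(\frac{t_2}{t_1}\Big)^n\exp\Big(\frac{Cd(x,y)^2}{t_2-t_1}\Big)\,u(t_2,y).
\]
\end{remark}
\begin{proof}[Proof of Theorem \ref{thm:geometry}]
By Lemma \ref{lem:basic}(i) and \eqref{eq:mono} we have $p^x_{t/2}\le C\theta_t(x)$. We use this bound repeatedly.

(a) Let $\psi$ be admissible with $b=\psi(x)-\psi(y)>0$, and let $S=\{|\psi-\psi(x)|\le b/2\}$. By \eqref{eq:moment}, both $\int_Sp_t^y$ and $\int_{M\setminus S}p_{t/2}^x$ are at most $C\sqrt t/b$. Lemma \ref{lem:mean}(ii) with $r=t/2$ and the Cauchy-Schwarz inequality on $S$ and on $M\setminus S$ give
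\[
e^{-n/4}\sqrt{p_t(x,y)}\le\Big(\theta_t(x)\int_Sp_t^y\Big)^{1/2}+\Big(\int_{M\setminus S}(p^x_{t/2})^2\Big)^{1/2}\le C\Big(\frac{\theta_t(x)\sqrt t}b\Big)^{1/2}.
\]
Taking the supremum over $\psi$, we obtain
\begin{equation}\label{eq:far}
d(x,y)\,p_t(x,y)\le C\sqrt t\,\theta_t(x).
\end{equation}
In particular, $d$ is finite. Next, Lemma \ref{lem:basic}(iii) applied to $p_t^x=P_{t/2}p_{t/2}^x$ shows that $\Gamma(p_t^x)\le C\theta_t(x)^2/t$. Therefore
\[
|p_t(x,y)-p_t(x,y')|\le C\theta_t(x)\,d(y,y')/\sqrt t.
\]
By (A2) it follows that $d$ separates points. It also follows that, for some $c_0=c_0(n)>0$,
\begin{equation}\label{eq:near}
p_t(x,y)\ge\tfrac12\theta_t(x)\qquad\text{if }d(x,y)\le c_0\sqrt t.
\end{equation}
Hence $V(x,c_0\sqrt t)\le2/\theta_t(x)$. On the other hand, \eqref{eq:far} gives for every $A>0$
\[
2^{-n}\theta_t(x)\le\theta_{2t}(x)=\int(p_t^x)^2\le e^n\theta_t(x)^2\,V(x,A\sqrt t)+\frac CA\,\theta_t(x).
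\]
For $A=2^{n+1}C$ this reads $V(x,A\sqrt t)\ge c/\theta_t(x)$. Both assertions now follow from $\theta_T\le\theta_t\le(T/t)^n\theta_T$ for $t\le T$.

(b) Let $T=d(x,y)^2/c_0^2$. By \eqref{eq:near} we may suppose that $W=T/t>1$. Put $m=(\theta_T(x)\theta_T(y))^{1/2}$. Using \eqref{eq:near} at both points and \eqref{eq:complex}, we find
\[
\tfrac12\max\{m,\theta_T(x)\}\le p_T(x,y)\le m.
\]
Consider the holomorphic function
\[
F(w)=m^{-1}(2w)^{-2n}\,p_{T/w}(x,y),\qquad \re w>1/2.
\]
On this half-plane $\re(T/w)\ge T/|2w|^2$ and $|2w|\ge1$. So \eqref{eq:complex} and \eqref{eq:mono} imply $|F|\le1$. Moreover, $F(1)\ge2^{-2n-1}$, and $0<F(w)\le F(W)$ for real $w\ge W$ by \eqref{eq:mono}.

We remove the slit $[W,\infty)$ from the half-plane. The sine maps the strip $0<\re\xi<\pi/2$ conformally onto $\{\re\zeta>0\}\setminus[1,\infty)$. Hence the harmonic measure of the slit, seen from $w=1$, is
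\[
\frac2\pi\arcsin\frac1{2W-1}\ge\frac1{\pi W}.
\]
The two-constants theorem yields $F(1)\le F(W)^{1/(\pi W)}$, so that $F(W)\ge e^{-CW}$. Consequently,
\[
p_t(x,y)=m(2W)^{2n}F(W)\ge\tfrac12W^n\theta_T(x)e^{-CW}\ge\tfrac12\theta_t(x)e^{-CW}.
\]

(c) Let $S\subset B$ with $\mu(S)\ge\mu(B)/2$. Put $\lambda=r^{-2}$ and $G=\lambda\int_0^\infty e^{-\lambda t}P_t1_S\dd t$, so that $0\le G\le1$. By (a) and (b), used for $r^2\le t\le2r^2$, there is $\eta=\eta(n)>0$ with $G\ge2\eta$ on $B$. If $z\notin B^*$, some admissible $\psi$ satisfies $\psi(x)-\psi(z)>Kr$, and then $\psi-\psi(z)\ge(K-1)r$ on $B$. By \eqref{eq:moment}, $G(z)\le\sqrt{8n}/(K-1)$. We fix $K$ such that this is at most $\eta$. Then $g=(G-\eta)_+\in\cF$ vanishes outside $B^*$, and $g\ge\eta$ on $B$.

Suppose that $f$ is bounded, vanishes on $S$ and has finite energy on $B^*\times B^*$, and extend it by zero. At $(z,w)$ we have
\[
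|\nabla(gf^2)|\le\|f\|_\infty^2|\nabla g|+2\|f\|_\infty\min\{g(z),g(w)\}|\nabla f|,
\]
so $gf^2\in\cF$. Testing $(\lambda-L)G=\lambda1_S$ with this function gives $\lambda\int Ggf^2=-\cE(G,gf^2)$. We claim that
\[
\nabla G\,\nabla(gf^2)\ge-g(z)g(w)(\nabla f)^2.
\]
If $g(z)g(w)=0$, the left-hand side is non-negative. Otherwise $\nabla G=\nabla g$, and the difference of the two sides is $(\nabla(gf))^2$. We conclude that
\[
\lambda\eta^2\int_Bf^2\le\frac12\iint_{B^*\times B^*}(\nabla f)^2\dd J.
\]
For a general $f$, let $a$ be a median of $f$ on $B$ and apply this estimate to the truncations of $(f-a)_+$ and $(f-a)_-$.

(d) Let $\psi$ be admissible, $0<a\le1/\sigma$ and $h=e^{a\psi}$. Then $|\nabla h|\le ea\min\{h(z),h(w)\}|\nabla\psi|$ for $J$-a.e.\ $(z,w)$. Put $Z(t)=P_th(y)$ and $\ell=2e^2a^2$. By Lemma \ref{lem:parts}, the argument for \eqref{eq:fisher} with the weight $\min\{h(z),h(w)\}$, and $\LY_n'$,
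\[
(Z')^2\le4e^2a^2\,Z\int h\,\Gamma\big(\sqrt{p_t^y}\big)\le\ell\,Z\Big(Z'+\frac ntZ\Big).
\]
For real $m$ and $\ell\ge0$ we have the implication
\begin{equation}\label{eq:quadratic}
m^2\le\ell\Big(m+\frac nt\Big)\quad\Longrightarrow\quad m\le\ell+\sqrt{\frac{n\ell}t}.
\end{equation}
With $m=Z'/Z$ this integrates to $P_th\le e^{2\ell t+n}h$. The same bound holds for $1/h$. By Lemma \ref{lem:mean}(ii),
\[
p_t(x,y)\le C\int\frac{(p_{t/2}^x)^2}h\int h\,p_t^y\le C\theta_t(x)\exp\big(6e^2a^2t-a(\psi(x)-\psi(y))\big).
\]
Optimize over $\psi$ and, for $x\ne y$, choose $a=d(x,y)/(12e^2t)\le1/\sigma$.

(e) By (a), $\mu(M)$ is finite, and (c) gives $\lambda_1\ge cR^{-2}$. With $a=1/\mu(M)$ we have
\[
\theta_{2t}(x)-a=\|p_t^x-a\|_2^2\le e^{-\lambda_1t}\theta_t(x)\le2^ne^{-\lambda_1t}\theta_{2t}(x).
\]
Choose $t$ with $2^ne^{-\lambda_1t}=1/3$. Then $\theta_{2t}\le3a/2$, and so $p_{2t}(x,y)=a+\langle p_t^x-a,p_t^y-a\rangle\ge a/2$ for all $x,y$. Now \eqref{eq:far} shows that $R^2\le Ct\le C/\lambda_1$.
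\end{proof}

\section{Two-sided heat kernel estimates}\label{sec:main}
For $T>0$, let $\mathcal S_T$ be the set of functions $v:[0,T]\times M\to\R$ such that $v$ and $\partial_sv$ are bounded and continuous, and
\[
\partial_sv(s,\cdot)\ge\Ps(v(s,\cdot))\qquad\text{for every }s\in[0,T].
\]
We define the action by
\[
D_T(x,y)=\sup\{v(0,x)-v(T,y):v\in\mathcal S_T\}.
\]
The heat kernel does not enter this definition. If $\Ps(v)$ is replaced by the squared Euclidean gradient, the supremum equals $|x-y|^2/4T$.

The next lemma is the key to the upper bound. It uses only the symmetry of $J$.

\begin{lemma}\label{lem:CS}
Let $f,g>0$ and $v$ be Borel functions for which the right-hand sides below are finite. Then
\begin{equation}\label{eq:CS}
\cE(f,g)^2\le\int fN(g)\ \int gN(f).
\end{equation}
If $A\ge1$ and $\cE(f,v)$ converges absolutely, then
\begin{equation}\label{eq:young}
\cE(f,v)\le A\int f\,\Ps(v)+\frac1A\int N(f).
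\end{equation}
\end{lemma}
\begin{proof}
Write $f_s=(1-s)f(x)+sf(y)$, and define $g_s$ in the same way. By \eqref{eq:N},
\[
\int fN(g)=\iint(\nabla g)^2\int_0^1\frac{sf(x)}{g_s}\dd s\dd J.
\]
The substitution $(x,y,s)\mapsto(y,x,1-s)$ preserves $g_s$ and turns the numerator into $(1-s)f(y)$. Averaging the two expressions gives the first of the identities
\[
\int fN(g)=\frac12\iint(\nabla g)^2\int_0^1\frac{f_{1-s}}{g_s}\dd s\dd J,\qquad
\int gN(f)=\frac12\iint(\nabla f)^2\int_0^1\frac{g_s}{f_{1-s}}\dd s\dd J.
\]
The second follows by exchanging $f$ and $g$ and replacing $s$ by $1-s$. The two weights are reciprocal, so \eqref{eq:CS} is the Cauchy-Schwarz inequality for the measure $\frac12\mathrm ds\dd J$.

For $b\in[0,1)$, the minimum of $\Upsilon(z)+bz$ over $z\in\R$ is $-b-(1-b)\log(1-b)\ge-b^2$. Suppose that $f(x)\ge f(y)$, and take $z=\nabla v$ and $b=(f(x)-f(y))/(Af(x))$. Multiplying by $Af(x)$, we get
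\[
\nabla f\,\nabla v\le Af(x)\Upsilon(\nabla v)+\frac{(\nabla f)^2}{Af(x)}
\le A\big(f(x)\Upsilon(\nabla v)+f(y)\Upsilon(-\nabla v)\big)+\frac1A\nabla f\,\nabla\log f.
\]
The outer inequality is symmetric in $x$ and $y$, so it holds for all pairs. Integrate it against $\frac12J$ and note that $\nabla f\,\nabla\log f=f(x)\Upsilon(\nabla\log f)+f(y)\Upsilon(-\nabla\log f)$.
\end{proof}

\begin{theorem}\label{thm:main}
Assume $\LY_n$. Then for all $x,y\in M$, $t>0$ and $\eps\in(0,1)$,
\[
\eps^n\,e^{-D_{(1-\eps)t}(x,y)}\le\frac{p_t(x,y)}{p_t(x,x)}\le e^{6n/\eps}\,e^{-D_{(1+\eps)t}(x,y)}.
\]
Consequently, there is a constant $C_\eps$ depending only on $n$ and $\eps$ such that
\[
\frac{C_\eps^{-1}}{V(x,\sqrt t)}\,e^{-D_{(1-\eps)t}(x,y)}\le p_t(x,y)\le\frac{C_\eps}{V(x,\sqrt t)}\,e^{-D_{(1+\eps)t}(x,y)}.
\]
\end{theorem}
\begin{remark}
(i) For the fractional Laplacian on $\R^Q$, the theorem and \eqref{eq:HK} below identify the action as $D_t(x,y)=(Q+\beta)\log(1+|x-y|t^{-1/\beta})+O(1)$. A constant factor in front of $D_t$, which is harmless for Gaussian tails, would here change the order of decay.

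(ii) The theorem yields a comparison principle. Let $k$ and $\tilde k$ be two kernels on $(M,\mu)$ which satisfy (A1), (A2) and $\LY_n$, and suppose that $\tilde k\le\Lambda k$. Rescaling time in $\mathcal S_{\Lambda T}$ shows that $\tilde D_T\ge D_{\Lambda T}$. Therefore
\[
\frac{\tilde p_t(x,y)}{\tilde p_t(x,x)}\le\eps^{-n}e^{6n/\eps}\,\frac{p_s(x,y)}{p_s(x,x)},\qquad s=\frac{1+\eps}{1-\eps}\,\Lambda t.
\]
\end{remark}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The second statement follows from the first and Theorem \ref{thm:geometry}(a). For the lower bound, let $\delta>0$ and
\[
v(s,\cdot)=\log\big(p^x_{\eps t+s}+\delta\big)+n\log(\eps t+s),\qquad 0\le s\le(1-\eps)t.
\]
By Lemma \ref{lem:basic}(i) and (iii), $v$ and $\partial_sv$ are bounded. From $N(u+\delta)\le N(u)$ and $\LY_n$ we infer that $v\in\mathcal S_{(1-\eps)t}$. Letting $\delta\to0$ in $v(0,x)-v((1-\eps)t,y)\le D_{(1-\eps)t}(x,y)$ and using $\theta_{\eps t}\ge\theta_t$, we obtain the lower bound.

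For the upper bound, fix $v\in\mathcal S_{(1+\eps)t}$ and put $r=\eps t/4$ and $w=v(2r,\cdot)$. Since $v$ and $\Ps(v)$ are bounded, so are $\Gamma(v)$ and $\Gamma(e^v)$. Thus Lemma \ref{lem:parts} applies to $v(s,\cdot)$ and $e^{v(s,\cdot)}$. We shall bound $w$ from below near $x$ and from above as seen from $y$.

First we claim that
\begin{equation}\label{eq:step1}
P_rw(x)\ge v(0,x)-2n.
\end{equation}
For $0<\tau\le r$ let $s(\tau)=2\sqrt{r\tau}$, so that $A=s'(\tau)=\sqrt{r/\tau}\ge1$. Integrating $\LY_n$ gives $\int N(p_\tau^x)\le n/\tau$. By \eqref{eq:young}, with $v$ evaluated at time $s(\tau)$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int p_\tau^x\,v\ge-\cE(p_\tau^x,v)+A\int p_\tau^x\,\Ps(v)\ge-\frac n{A\tau}=-\frac n{\sqrt{r\tau}}.
\]
As $\tau\to0$, the integral $\int p_\tau^xv$ tends to $v(0,x)$ by (A2) and the boundedness of $\partial_sv$. Integration over $(0,r)$ proves \eqref{eq:step1}.

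Next we claim that
\begin{equation}\label{eq:step2}
\log P_t(e^w)(y)\le v((1+\eps)t,y)+\frac{2n}\eps.
\end{equation}
This time let $s(\tau)=(1+\eps)t-\tau-\frac\eps2\sqrt{t\tau}$ for $0\le\tau\le t$. Then $s(t)=2r$ and $s'=-(1+b)$ with $b=\frac\eps4\sqrt{t/\tau}$. With $h=e^{v(s(\tau),\cdot)}$ define
\[
Z=\int h\,p_\tau^y,\qquad m=\frac1Z\int h\,\partial_\tau p_\tau^y=-\frac{\cE(p_\tau^y,h)}Z,\qquad \ell=\frac1Z\int p_\tau^y\,N(h).
\]
Since $v\in\mathcal S_{(1+\eps)t}$, we have $Z'/Z\le m-(1+b)\ell$. By $\LY_n$, $\int hN(p_\tau^y)\le(m+n/\tau)Z$. Hence \eqref{eq:CS} gives $m^2\le\ell(m+n/\tau)$, and \eqref{eq:quadratic} leads to
\[
\frac{Z'}Z\le\sqrt{\frac{n\ell}\tau}-b\ell\le\frac n{4b\tau}=\frac n{\eps\sqrt{t\tau}}.
\]
Since $\log Z\to v((1+\eps)t,y)$ as $\tau\to0$, integration over $(0,t)$ proves \eqref{eq:step2}.

Finally, we insert \eqref{eq:step1} and \eqref{eq:step2} into Lemma \ref{lem:jensen} with $s=t$. Using $e^{H_r(x)}\le\theta_{2r}(x)\le(2/\eps)^n\theta_t(x)$, we arrive at
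\[
\log\frac{p_t(x,y)}{\theta_t(x)}\le n\Big(\log\frac2\eps+\frac\eps4+2+\frac2\eps\Big)-\big(v(0,x)-v((1+\eps)t,y)\big).
\]
The first term on the right is at most $6n/\eps$. It remains to optimize over $v$.
\end{proof}

\section{Application to the discrete case}\label{sec:discrete}
Let $M$ be a finite connected graph with arbitrary positive vertex weights $\mu(x)$ and symmetric edge weights $\omega_{xy}$, and let $k(x,\{y\})=\omega_{xy}/\mu(x)$. Then (A1) and (A2) hold. We use two known results on positive solutions of $\partial_tu=Lu$. By \cite[Section 4]{BHLLMY}, the condition $CDE(n,0)$ implies
\[
\frac{\Gamma(\sqrt u)}u-\frac{\partial_t\sqrt u}{\sqrt u}\le\frac n{2t}.
\]
By \cite{DKZ}, the condition $CD(F;0)$ with $F(z)=z^2/n$ implies $-L(\log u)\le n/t$. Applying these estimates to $u=p^y_{t+\delta}$ and letting $\delta\to0$, we obtain $\LY_n'$ and $\LY_n$, respectively. This proves the following.

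\begin{corollary}
If a finite connected weighted graph satisfies $CDE(n,0)$, then all conclusions of Theorem \ref{thm:geometry} hold. If it satisfies $CD(F;0)$ with $F(z)=z^2/n$, then the conclusions of Theorems \ref{thm:harnack}, \ref{thm:geometry} and \ref{thm:main} hold. The constants do not depend on the size of the graph, on its degrees or on its weights.
\end{corollary}

If $k(x,M)\le1$ and $k(x,\{y\})\ge\alpha$ on all edges, then $d$ lies between $\sqrt2$ and $\sqrt{2/\alpha}$ times the combinatorial distance. One then recovers estimates of the type proved in \cite{HLLY} under the stronger condition $CDE'(n,0)$, and $\alpha$ enters only through this change of metric.

The corollary would be false for the Bakry-\'Emery condition. On the complete graph with $m$ vertices, the operator $Lf=\bar f-f$, where $\bar f$ is the mean of $f$, satisfies $\Gamma_2(f)=\frac14(Lf)^2+\frac34\operatorname{Var}(f)$. Thus $CD(0,4)$ holds for every $m$. All non-zero distances are equal, however, so the doubling constant is $m$.

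\section{Characterization for stable-like operators}\label{sec:stable}
Let $(M,\varrho)$ be an unbounded metric space with compact closed balls, and suppose that its open balls $E(x,r)$ satisfy $\mu(E(x,r))\asymp r^Q$ for all $x\in M$ and $r>0$. We call $L$ stable-like of order $\beta\in(0,2)$ if $k(x,\mathrm dy)=j(x,y)\mu(\mathrm dy)$ with a symmetric Borel function $j\asymp\varrho^{-Q-\beta}$. Constants may now depend on these data. For such operators (A1) and (A2) hold, and
\begin{equation}\label{eq:HK}
p_t(x,y)\asymp\frac t{\big(t^{1/\beta}+\varrho(x,y)\big)^{Q+\beta}},\qquad t>0,\ x,y\in M.
\end{equation}
See \cite{CK} and, for this generality, \cite{CKW,GrHH}.

\begin{lemma}\label{lem:time}
We have $|\partial_tp_t(x,y)|\le Cp_t(x,y)/t$.
\end{lemma}
\begin{proof}
Suppose that $p_{at}\le bp_t$ for all $t$, where $a,b>0$. Composing the non-negative kernel $bp_t-p_{at}$ with itself gives
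\[
2b\,p_{(1+a)t}\le b^2p_{2t}+p_{2at}\le(b^2+b)p_{2t}.
\]
So the hypothesis also holds for the pair $(\frac{1+a}2,\frac{1+b}2)$, and by induction for $(1+2^{-i}(a-1),1+2^{-i}(b-1))$. Letting $i\to\infty$, we obtain $(a-1)t\,\partial_tp_t\le(b-1)p_t$. By \eqref{eq:HK} we may take $a=2$ and $a=1/2$.
\end{proof}

\begin{theorem}\label{thm:criterion}
For a stable-like operator of order $\beta$, the following are equivalent.
\begin{itemize}
\item[(a)] $\LY_n$ holds for some $n$.
\item[(b)] There are $\gamma>\beta/2$ and $C$ such that for all $t>0$, $x,y\in M$ and bounded $f$,
\[
|P_tf(x)-P_tf(y)|\le C\big(t^{-1/\beta}\varrho(x,y)\big)^\gamma\|f\|_\infty.
\]
\item[(c)] There is $C$ such that $\|\Gamma(P_tf)\|_\infty\le Ct^{-1-Q/\beta}\|f\|_2^2$ for all $t>0$ and $f\in L^2(\mu)$.
\end{itemize}
\end{theorem}
\begin{proof}
Write $T_r=P_{r^\beta}$, $K_r=p_{r^\beta}$, $\varrho=\varrho(x,y)$ and
\[
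[f]_{x,r}^2=\int_{E(x,r)}\big(f(y)-f(x)\big)^2\varrho^{-Q-\beta}\dd\mu(y).
\]
For continuous $f$ this quantity is lower semicontinuous in $x$, by Fatou's lemma. So a continuous upper bound for it which holds almost everywhere holds everywhere. We add a fourth condition:
\begin{itemize}
\item[(d)] $[K_r(\cdot,z)]_{x,r}\le Cr^{-\beta/2}K_r(x,z)$ for all $x,z\in M$ and $r>0$.
\end{itemize}

(a)$\Leftrightarrow$(d). By Lemma \ref{lem:time}, (a) is equivalent to $\Ps(\log K_r(\cdot,z))\le Cr^{-\beta}$. Let $\xi(y)=K_r(y,z)/K_r(x,z)$. By \eqref{eq:HK}, $|\log\xi|\le C+C\log(1+\varrho/r)$. Outside $E(x,r)$ we have $j(x,y)\le Cr^{-\beta}K_r(x,y)$. Together with $\Upsilon(\log\xi)\le\xi+|\log\xi|$, this gives
\[
\int_{M\setminus E(x,r)}\Upsilon(\log\xi)\,j(x,\cdot)\le Cr^{-\beta}\Big(\frac{p_{2r^\beta}(x,z)}{p_{r^\beta}(x,z)}+1\Big)\le Cr^{-\beta}.
\]
On $E(x,r)$ we have $\Upsilon(\log\xi)\asymp(\xi-1)^2$. The equivalence follows.

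(b)$\Rightarrow$(c). Apply (b) at time $t/2$ to $P_{t/2}f$, which is bounded by $Ct^{-Q/2\beta}\|f\|_2$. Since $2\gamma>\beta$, we have $\int\min\{1,t^{-1/\beta}\varrho\}^{2\gamma}\varrho^{-Q-\beta}\dd\mu(y)\le C/t$, and (c) follows.

(c)$\Rightarrow$(d). Fix $0<\delta<R$, and let $[\,\cdot\,]'_{x,r}$ be the seminorm obtained by integrating only over $\delta\le\varrho<r$. By \eqref{eq:HK} the number
\[
A=\sup\big\{r^{\beta/2}[K_r(\cdot,z)]'_{x,r}/K_r(x,z):x,z\in M,\ r\le R\big\}
\]
is finite. Let $0<\eta^\beta\le1/2$, $r\le R$ and $m=K_r(x,z)$. We have $K_r(\cdot,z)=T_{\eta r}g$ with $g=p^z_{(1-\eta^\beta)r^\beta}$. Split $g=g_1+g_2$, where $g_1=g1_{E(x,r)}$. Since $g_1\le Cm$, condition (c) yields
\[
[T_{\eta r}g_1]_{x,\eta r}\le C_\eta r^{-\beta/2}m.
\]
For $\varrho\ge r$ we have $K_{\eta r}(x,y)\le C\eta^\beta K_r(x,y)$, and so $T_{\eta r}g_2(x)\le C\eta^\beta T_rg(x)\le C\eta^\beta m$. By Minkowski's inequality,
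\[
[T_{\eta r}g_2]'_{x,\eta r}\le A(\eta r)^{-\beta/2}\,T_{\eta r}g_2(x)\le CA\eta^{\beta/2}r^{-\beta/2}m.
\]
The annulus $\eta r\le\varrho<r$ contributes at most $C_\eta r^{-\beta/2}m$ to $[K_r(\cdot,z)]_{x,r}$. Altogether $A\le C_\eta+C\eta^{\beta/2}A$. For small $\eta$ this bounds $A$ independently of $\delta$ and $R$, which proves (d).

(d)$\Rightarrow$(b). The point is to gain over the exponent $\beta/2$. We use a variant of the hole-filling technique \cite{Wi}. By Minkowski's inequality, (d) implies
\begin{equation}\label{eq:reverse}
[T_rg]_{x,r}\le Cr^{-\beta/2}\,T_r|g-a|(x)\qquad\text{for all }a\in\R,
\end{equation}
whenever $T_r|g|(x)<\infty$. Let $|f|\le1$, $t=R^\beta$ and $u=P_tf$. Fix $x$, and consider the measure $\mathrm d\nu=(u(y)-u(x))^2\varrho^{-Q-\beta}\mathrm d\mu(y)$. Using \eqref{eq:reverse} with $r=R$ on $E(x,R)$ and $|u|\le1$ outside, we get $\nu(M)\le C/t$.

If $r^\beta\le t/2$, then $u=T_rg$ with $g=P_{t-r^\beta}f$, and $\|g-u\|_\infty\le Cr^\beta/t$ by Lemma \ref{lem:time}. Further, $\int K_r(x,y)(1+\varrho/r)^{\beta/2}\mathrm d\mu(y)\le C$, so the Cauchy-Schwarz inequality and \eqref{eq:HK} give
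\begin{align*}
\big(T_r|u-u(x)|(x)\big)^2&\le C\int\frac{K_r(x,y)\,(u(y)-u(x))^2}{(1+\varrho/r)^{\beta/2}}\dd\mu(y)\\
&\le Cr^\beta\int\min\Big\{\frac\varrho r,\frac r\varrho\Big\}^{\beta/2}\dd\nu .
\end{align*}
Now \eqref{eq:reverse} with $a=u(x)$ shows that
\begin{equation}\label{eq:hole}
\nu(E(x,r))\le C\int\min\Big\{\frac\varrho r,\frac r\varrho\Big\}^{\beta/2}\dd\nu+\frac{Cr^\beta}{t^2}.
\end{equation}
For $r^\beta>t/2$ this holds as well, because $\nu(M)\le C/t$.

Let $0<\kappa\le\beta/4$, $0<\delta<R$ and $I=\int\max\{\varrho,\delta\}^{-\kappa}\dd\nu<\infty$. We integrate \eqref{eq:hole} against $\kappa r^{-\kappa-1}\mathrm dr$ over $(\delta,R)$. The left-hand side becomes at least $I-R^{-\kappa}\nu(M)$. On the right-hand side we use
\[
\int_\delta^R\min\Big\{\frac\varrho r,\frac r\varrho\Big\}^{\beta/2}r^{-\kappa-1}\dd r\le\frac6\beta\max\{\varrho,\delta\}^{-\kappa}.
\]
The result is $I\le C\kappa I+CR^{-\beta-\kappa}$, with $C$ independent of $\kappa$. Fix $\kappa$ with $C\kappa\le1/2$ and let $\delta\to0$. Then $\int\varrho^{-\kappa}\dd\nu\le CR^{-\beta-\kappa}$, and hence
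\[
r^{-Q}\int_{E(x,r)}(u-u(x))^2\le C(r/R)^{\beta+\kappa}\qquad\text{for all }x\in M,\ r>0.
\]
For $r=\varrho(x,y)$ we have $E(x,r)\subset E(y,2r)$. Comparing $u(x)$ and $u(y)$ with the mean of $u$ over $E(x,r)$, we obtain (b) with $\gamma=(\beta+\kappa)/2$.
\end{proof}

The criterion shows that the non-local Li-Yau inequality needs neither curvature bounds nor smoothness. Unlike \eqref{eq:HK}, it is not stable under bounded changes of the kernel.

\begin{corollary}
\begin{itemize}
\item[(i)] Let $M$ be a unimodular group with Haar measure $\mu$, for instance a Carnot group. Then every stable-like operator with a left-invariant kernel $j$ satisfies $\LY_n$ for some $n$.
\item[(ii)] Let $\cA=-\operatorname{div}(a\operatorname{grad})$ on $\R^Q$, where $a$ is symmetric, measurable, bounded and uniformly elliptic. For all sufficiently small $\beta$, the operator $-\cA^{\beta/2}$ satisfies $\LY_n$ for some $n$.
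\item[(iii)] For every $\beta\in(0,2)$ and every integer $Q\ge2$ there is a stable-like operator of order $\beta$ on $\R^Q$ for which $\LY_n$ fails for all $n$.
\end{itemize}
\end{corollary}
\begin{proof}
(i) The function $\Gamma(p_t^z)(x)$ depends only on $z^{-1}x$. By unimodularity its integral in $z$ equals its integral in $x$, which is $\cE(p_t^z,p_t^z)\le\theta_t(z)/t\le Ct^{-1-Q/\beta}$ by the spectral theorem. Since $\Gamma(P_tf)(x)\le\|f\|_2^2\int\Gamma(p_t^z)(x)\dd\mu(z)$, condition (c) of Theorem \ref{thm:criterion} holds.

(ii) By Aronson's Gaussian bounds \cite{Ar} and subordination, $-\cA^{\beta/2}$ is stable-like of order $\beta$. Nash's theorem \cite{Na} provides $\gamma\in(0,1]$ such that
\[
|e^{-s\cA}f(x)-e^{-s\cA}f(y)|\le C\big(|x-y|/\sqrt s\big)^\gamma\|f\|_\infty.
\]
The $\beta/2$-stable subordinator satisfies $\mathbb E\,S_t^{-\gamma/2}=Ct^{-\gamma/\beta}$. So condition (b) holds when $\beta<2\gamma$.

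(iii) We take a fractional power of Meyers' operator \cite{Me}. Let $\gamma=\beta/2$ and $\hat x=x/|x|$, and put
\[
a(x)=\hat x\otimes\hat x+\frac{\gamma(\gamma+Q-2)}{Q-1}\,(\mathrm{Id}-\hat x\otimes\hat x).
\]
Then $h(x)=|x|^{\gamma-1}x_1$ is a weak solution of $\cA h=0$ on $\R^Q$. Uniqueness for the Cauchy problem among solutions of polynomial growth \cite{Ar} gives $e^{-s\cA}h=h$. For $L=-\cA^{\beta/2}$ we have $P_t|h|<\infty$ by \eqref{eq:HK}, and therefore $P_th=h$ by subordination. If $\LY_n$ held, \eqref{eq:reverse} would imply $[h]_{0,1}<\infty$. But $[h]_{0,1}^2=\int_{|y|<1}\hat y_1^2\,|y|^{-Q}\dd y=\infty$.
\end{proof}

\end{document}
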